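# Inertia groups, simplicity and traces for arbitrary reduced twisted crossed products

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a necessary and sufficient condition for simplicity of the reduced twisted crossed product of an arbitrary C\*-algebra by an arbitrary discrete group. It involves one irreducible representation and one amenable subgroup. In particular, a minimal action has simple crossed product as soon as one irreducible representation has C\*-simple stabilizer. For hyperbolic groups, mapping class groups and Out(Fₙ), the crossed product of a minimal action is simple if and only if it is prime. We also strictly strengthen Suzuki's theorems on simplicity and tracial weights of non-unital crossed products.

## 1. Introduction

Throughout, Γ is a discrete group and $(\alpha,u)$ is a twisted action of Γ on a C\*-algebra $A\neq0$. We do not assume that $A$ is unital or separable. The reduced twisted crossed product $C=A\rtimes_r\Gamma$ is the closed span of the spaces $A\lambda_g$, where
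$$\lambda_ga\lambda_g^*=\alpha_g(a),\qquad \lambda_g\lambda_h=u(g,h)\lambda_{gh}.$$
For $\Lambda\le\Gamma$, put $C_\Lambda=A\rtimes_r\Lambda$. Let $E_\Lambda:C\to C_\Lambda$ be the canonical faithful conditional expectation, and put $E=E_{\{e\}}$.

Ideals are closed and two-sided. A subalgebra normalized by the $\lambda_g$ is *Γ-simple* if it has no nontrivial invariant ideal. The action is *minimal* if $A$ is Γ-simple. Minimality is necessary for simplicity of $C$. We write $\operatorname{Rad}\Lambda$ for the amenable radical of Λ. The trivial group counts as C\*-simple.

### Previous results

* **C\*-simple groups.** Minimality implies simplicity when $A$ is unital, by Breuillard–Kalantar–Kennedy–Ozawa [BKKO] and Bryder–Kennedy [BK]. Suzuki [Su] replaced the unit by a *completely full* element. This is a positive contraction $a$ such that $f(a)$ is full whenever $f\in C_0(0,1]_+$ and $f(1)>0$.
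* **Commutative algebras.** For a minimal action on a compact space, Ozawa [Oz] showed that one C\*-simple stabilizer implies simplicity. After work of Hartman–Kalantar [HK], the converse for countable groups was proved by Bray–Kennedy [BrK] and independently by Boldrini [Bo]. Other characterizations are due to Kawabe [Ka] and Kalantar–Scarparo [KSc].
* **Noncommutative algebras.** Sufficient conditions are due to Archbold–Spielberg [AS] and Bryder [Br]. Kennedy–Schafhauser [KS] gave a characterization when a cohomological obstruction vanishes. For minimal actions of FC-hypercentral groups, which are amenable, simplicity is equivalent to primeness (Echterhoff [Ec]). Primeness has been characterized dynamically for all groups by Geffen–Ursu [GU] and Kennedy–Kroell–Sehnem [KKS].
* **Induced ideals.** Maximal ideals of $C_r^*(\Gamma)$ are induced from amenable subgroups [BBLS]. Proper ideals of étale groupoid algebras lie in ideals induced from isotropy groups [CN].
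* **Traces.** Tracial states factor through $E_{\operatorname{Rad}\Gamma}$ [BKKO, BK]. Suzuki [Su] extended this to tracial weights under a non-degeneracy hypothesis recalled in Section 7.

### New results

The group Γ acts on the spectrum $\hat A$. Let $U_g$ be the interior of the fixed point set of $g$, and let $A_g$ be the ideal with spectrum $U_g$. For an irreducible representation π, let $\Gamma_\pi$ be the stabilizer of its class. Define the *inertia group* and the *inertia algebra* by
$$N_\pi=\{g:[\pi]\in U_g\}\le\Gamma_\pi,\qquad R=\overline{\operatorname{span}}\bigcup_g A_g\lambda_g .$$
A *boundary stabilizer* of a group Λ is the stabilizer of a point of its Furstenberg boundary $\partial_F\Lambda$. It is amenable.

**Theorem 1.** Suppose the action is minimal. Fix any irreducible representation π of $A$ and any boundary stabilizer $K$ of $N_\pi$. The following are equivalent.

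1. $C$ is simple.
2. $R$ is Γ-simple.
3. $\operatorname{Ind}_K^\Gamma\sigma$ is faithful for every irreducible representation σ of $C_K$ whose restriction to $A$ is a multiple of π.

Moreover, for any action, minimal or not, every maximal ideal of $C$ is the kernel of a representation induced from an irreducible representation of $C_K$ for some amenable $K\le\Gamma$.

For $s\in\Gamma_\pi$ choose unitaries $V_s$ with $\operatorname{Ad}V_s\circ\pi=\pi\circ\alpha_s$ and $V_e=1$. The Mackey cocycle $\omega_\pi$ is defined by $\pi(u(s,t))V_{st}=\omega_\pi(s,t)V_sV_t$.

**Theorem 2.** Suppose the action is minimal. Then $C$ is simple if one irreducible representation π satisfies one of the following.

* (a) $N_\pi$ is C\*-simple. This holds if $\Gamma_\pi$, or the stabilizer of $\ker\pi$, is C\*-simple.
* (b) $C_r^*(\Lambda,\omega_\pi)$ is simple for some group Λ with $N_\pi\le\Lambda\le\Gamma_\pi$.

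For $a\in A$ put
$$m(a)=\inf_{n\ge1,\ s_1,\dots,s_n\in\Gamma}\ \sup_{\pi\in\hat A}\ \frac1n\sum_{k=1}^n\|\pi(\alpha_{s_k}(a))\|.$$
Say that Γ satisfies **(∗)** if it is countable and is either linear in characteristic zero or has only countably many amenable subgroups.

**Theorem 3.** Suppose Γ is C\*-simple and the action is minimal. Then $C$ is simple in each of the following cases.

* (a) $m(a)>0$ for some $a\in A$. This holds if $A$ has a completely full element, or is prime, or has an invariant state.
* (b) Γ satisfies (∗), and $A$ is not a direct sum of infinitely many nonzero ideals permuted transitively by Γ. The latter holds, for example, if $\hat A$ is connected.

**Theorem 4.**

* (a) Let Γ be a countable group whose amenable subgroups are all finitely generated and virtually nilpotent. Then $C$ is simple if and only if the action is minimal and $C$ is prime.
* (b) Let Γ be torsion-free hyperbolic and $A$ separable. Then $C$ is simple if and only if the action is minimal and some $N_\pi$ is C\*-simple, equivalently, not infinite cyclic.

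Part (a) covers hyperbolic groups, mapping class groups of finite type surfaces, and $\operatorname{Out}(F_n)$, whose amenable subgroups are finitely generated and virtually abelian. It also covers subgroups and finite products of these groups. Combined with [GU, KKS] and stabilization, it gives a complete dynamical characterization of simplicity for all their twisted actions.

A tracial weight is *proper* if it is nonzero, densely defined and lower semicontinuous. For such a weight τ on $C$, let $\pi_\tau$ be its GNS representation. Let $Z$ be the centre of $M=\pi_\tau(A)''$, and let $\mathbb E:\pi_\tau(C)''\to M$ be the trace-preserving expectation.

**Theorem 5.** The element $h_g=|\mathbb E(\pi_\tau(\lambda_g))|^2$ lies in $Z$. If χ is a character of $Z$ with stabilizer $\Gamma_\chi$, then $\chi(h_g)=0$ unless $g\in\operatorname{Rad}\Gamma_\chi$. Moreover, $\tau=\tau\circ E_{\operatorname{Rad}\Gamma}$ in each of the following cases.

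* (a) No nonzero positive element of $Z$ is annihilated by all Γ-invariant states of $Z$.
* (b) Γ satisfies (∗), and no Γ-orbit of projections in $Z$ is an infinite orthogonal family.

### Comparison and limits

Theorems 3(a) and 5(a) contain Suzuki's simplicity and trace theorems, and both inclusions are strict (Section 7). Theorem 2 extends Ozawa's theorem to all coefficient algebras and twists. Theorem 4(a) carries Echterhoff's equivalence to a large class of nonamenable groups. Theorem 4(b) is a noncommutative Bray–Kennedy theorem for torsion-free hyperbolic groups. The untwisted unital prime case of Theorem 3(a) is in [Br]. To my knowledge, all five theorems are new in the stated generality.

Two examples show what cannot be improved.

* For $A=c_0(\Gamma/\Lambda)$ with $\Lambda\ne\{e\}$ amenable, $C\cong\mathcal K(\ell^2(\Gamma/\Lambda))\otimes C^*(\Lambda)$. So the exclusions in Theorems 3(b) and 5(b) cannot be dropped. Taking an ICC subgroup $\Lambda=\mathbb Z^2\rtimes\mathbb Z$ shows that the conclusion of Theorem 4(a) fails for $SL_3(\mathbb Z)$.
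* The crossed product of the minimal skew product $(x,y)\mapsto(e^{2\pi i\theta}x,xy)$ of $\mathbb T^2$, with θ irrational, is simple. It is a twisted crossed product of $C(\mathbb T)$ by $\mathbb Z^2$ in which every stabilizer is $\mathbb Z$. So the converse of Theorem 2 fails for general groups.

For general Γ our complete criterion is therefore the representation-theoretic one in Theorem 1. We do not claim a purely dynamical one.

## 2. Preliminaries

Let ℓ be the left regular representation of Γ. We use the following known facts.

**(F1)** The orbit closure of any probability measure on a boundary contains all point masses. Boundary stabilizers of Λ are amenable, and they are trivial if and only if Λ is C\*-simple [KK; BKKO, Proposition 2.7 and Theorem 3.1].

**(F2)** C\*-simple groups have trivial amenable radical, and their normal subgroups are C\*-simple. A group with trivial amenable radical is C\*-simple if it is linear or has only countably many amenable subgroups [BKKO].

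**(F3)** If $\Lambda\le\Gamma$ and $g\in\Lambda\setminus\operatorname{Rad}\Lambda$, then $\|\frac1n\sum_k\ell(s_kgs_k^{-1})\|$ can be made arbitrarily small with $s_1,\dots,s_n\in\Lambda$ [Haa]. If Λ is C\*-simple, this can be done simultaneously for any finite set of elements $g\ne e$ of Λ [Haa, Ke].

**(F4)** After tensoring with $\mathcal K(\ell^2\Gamma)$, a twisted crossed product becomes an untwisted one, compatibly with all $C_\Lambda$. If $H\lhd\Gamma$, then $C$ is a reduced twisted crossed product $C_H\rtimes_r(\Gamma/H)$, in which the subgroup $\Lambda/H$ corresponds to $C_\Lambda$ [PR; Su, §2.4].

The first lemma is Herz's majorization principle.

**Lemma 2.1.** If $b_k\in A\lambda_{g_k}$ are contractions, then $\|\sum_kb_k\|\le\|\sum_k\ell(g_k)\|$.

*Proof.* In a faithful regular representation on $\ell^2(\Gamma,\mathcal H)$,
$$\Big\|\Big(\sum_k b_k\xi\Big)(t)\Big\|\le\sum_k\|\xi(g_k^{-1}t)\|.$$
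Take $\ell^2$-norms in $t$. ∎

**Lemma 2.2.** Let $A\subset D\subset C$ be a C\*-algebra normalized by all $\lambda_g$, and let $J$ be an invariant ideal of $D$. A state of $C$ that annihilates $J$ annihilates the ideal $\langle J\rangle$ of $C$ generated by $J$. In particular, $\langle J\rangle\ne C$ if $J\ne D$.

*Proof.* Since $A$ contains an approximate unit for $C$, multipliers of $A$ multiply $J$ into itself. Invariance then shows that $\langle J\rangle$ is the closed span of the spaces $J\lambda_g$. For a state ψ we have $|\psi(j\lambda_g)|^2\le\psi(jj^*)$, which gives the first claim. For the second, extend to $C$ a state of $D$ annihilating $J$. ∎

The sets $U_g$ satisfy
$$U_e=\hat A,\quad U_{g^{-1}}=U_g,\quad sU_g=U_{sgs^{-1}},\quad U_g\cap gU_h=U_g\cap U_h\subset U_{gh}.$$
Hence $R$ is a C\*-algebra that contains $A$ and is normalized by the $\lambda_g$. Also, $N_\pi=\{g:\pi(A_g)\ne0\}$ is a group depending only on $\ker\pi$, and $sN_\pi s^{-1}=N_{s\pi}$. So $N_\pi$ is normal in $\Gamma_\pi$ and in the stabilizer of $\ker\pi$.

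**Lemma 2.3.** Let φ be a pure state of $A$ with GNS representation π, and let ψ be a state of $C$ extending φ.

1. If $g\notin\Gamma_\pi$, then $\psi(A\lambda_g)=0$.
2. If $g\notin N_\pi$, then $\psi(A_g\lambda_g)=0$.
3. If $g\in N_\pi$ and $\psi(A_g\lambda_g)=0$, then $\psi(A\lambda_g)=0$.

*Proof.* (1) Let $(\sigma,\zeta)$ be the GNS pair of ψ. The subspace $\overline{\sigma(A)\zeta}$ contains ζ and carries π. Its image under $\sigma(\lambda_g)$ carries $\pi\circ\alpha_g^{-1}$. These irreducible representations are inequivalent, so the two subspaces are orthogonal.

(2) Here $\varphi(A_g)=0$. Apply the Cauchy–Schwarz inequality.

(3) An approximate unit $(e_i)$ of $A_g$ satisfies $\varphi(e_i)\to1$. Hence $\psi(b)=\lim\psi(e_ib)=0$ for $b\in A\lambda_g$. ∎

## 3. Proofs of Theorems 1 and 2

The first step is a noncommutative version of the uniqueness theorem for the interior of the isotropy of a groupoid [BNRSW]. Its proof follows the strategy of [AS].

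**Proposition 3.1.** Every nonzero ideal $I$ of $C$ satisfies $I\cap R\ne0$.

*Proof.* Suppose $I\cap R=0$. Choose $x\in I_+$ with $\|E(x)\|>2$. Choose a finite set $F\subset\Gamma\setminus\{e\}$ and $b_g\in A\lambda_g$ such that $y=E(x)+\sum_{g\in F}b_g$ satisfies $\|x-y\|<1$. Put $\delta=1/(|F|+1)$.

Let $P(A)$ be the pure state space. The GNS map $q:P(A)\to\hat A$ is continuous and open [Di, 3.4.11]. For $g\in F$, let $T_g$ be the set of $\varphi\in P(A)$ that have a state extension ψ to $C$ with $|\psi(b_g)|\ge\delta$. It is closed in $P(A)$, by weak\* compactness of the positive contractive functionals on $C$.

By Lemma 2.3(1), $g$ fixes $q(T_g)$ pointwise. So $q$ maps the interior of $T_g$ into $U_g$. Thus $T_g\setminus q^{-1}(U_g)$ is closed and nowhere dense. Choose a pure state φ outside these finitely many sets with $\varphi(E(x))>2$.

Since $R$ embeds in $C/I$, the state $\varphi\circ E|_R$ extends to a state ψ of $C$ annihilating $I$. Let $g\in F$. If $q(\varphi)\in U_g$, then $\psi(b_g)=0$ by Lemma 2.3(3). Otherwise $\varphi\notin T_g$, so $|\psi(b_g)|<\delta$. Therefore $|\psi(y)|>1$. But $|\psi(y)|=|\psi(y-x)|<1$, a contradiction. ∎

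In the rest of this section, φ is a pure state of $A$ with GNS representation π. The next lemma localizes at π the boundary argument used for traces in [BKKO, Haa].

**Lemma 3.2.** Let $\Lambda\le\Gamma_\pi$, and let $K$ be the stabilizer of a point $x$ of a Λ-boundary $X$. Let $H\lhd\Gamma$, and let $I$ be an ideal of $C$. Let $S$ be the set of states of $C$ that annihilate $I$ and agree with $\varphi\circ E$ on $C_H$. If $S\neq\emptyset$, then some $\psi\in S$ vanishes on $A\lambda_g$ for all $g\in\Lambda\setminus K$.

*Proof.* For $s\in\Lambda$, the pure states φ and $\varphi\circ\alpha_s^{-1}$ have equivalent GNS representations. By Kadison transitivity there is a unitary $c_s\in M(A)$ with $\varphi\circ\operatorname{Ad}c_s=\varphi\circ\alpha_s^{-1}$. Put $w_s=c_s\lambda_s$.

The automorphism $\operatorname{Ad}w_s$ preserves φ and maps $A\lambda_g$ onto $A\lambda_{sgs^{-1}}$. It therefore preserves $\varphi\circ E$, $C_H$ and $I$. So the weak\* compact set $S$ is invariant under composition with $\operatorname{Ad}w_s$.

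Take $\psi_0\in S$. Extend $\psi_0|_{C_\Lambda}$ to a state $\theta_0$ of $(M(A)\otimes C(X))\rtimes_r\Lambda$. In this algebra the $w_s$ implement the given action on $C(X)$. By (F1) and compactness, there is a net $(s_i)$ such that
$$\psi_0\circ\operatorname{Ad}w_{s_i}\to\psi\in S,\qquad \theta_0\circ\operatorname{Ad}w_{s_i}\to\theta,\qquad\theta|_{C(X)}=\delta_x.$$
The states ψ and θ agree on $C_\Lambda$, and $C(X)$ lies in the multiplicative domain of θ. For $g\in\Lambda\setminus K$, choose $f\in C(X)$ with $f(x)=1$ and $f(g^{-1}x)=0$. Then
$$\psi(a\lambda_g)=\theta(a\lambda_gf)=\theta\big((g\cdot f)a\lambda_g\big)=f(g^{-1}x)\,\psi(a\lambda_g)=0.\qquad∎$$

The kernel of $\operatorname{Ind}_K^\Gamma\sigma$ is the largest ideal of $C$ annihilated by $\sigma\circ E_K$.

**Lemma 3.3.** Let $K\le\Gamma_\pi$, and let $I$ be an ideal of $C$. Suppose some state θ of $C_K$ extends φ and satisfies $\theta(E_K(I))=0$. Then $I\subset\ker\operatorname{Ind}_K^\Gamma\sigma$ for some irreducible representation σ of $C_K$ whose restriction to $A$ is a multiple of π.

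*Proof.* Since φ is pure, the states θ in question form a weak\* compact face of the state space. So we may take θ pure. Let $(\sigma,\zeta)$ be its GNS pair. The subspaces $\sigma(\lambda_k)\overline{\sigma(A)\zeta}$, for $k\in K$, have dense span, and each carries π. Hence $\sigma|_A$ is a multiple of π. For $x\in I$ and $y,y'\in C_K$,
$$\theta(yE_K(x)y')=\theta(E_K(yxy'))=0.$$
Thus $\sigma(E_K(I))=0$. ∎

**Proof of Theorem 1.** Lemma 2.2 gives (1)⇒(2), and (1)⇒(3) is clear. If (2) holds, a nonzero ideal of $C$ contains $R$ by Proposition 3.1, so it equals $C$. This is (2)⇒(1).

Assume (3), and let $J\ne R$ be an invariant ideal of $R$. The ideal $I=\langle J\rangle$ is proper, so $I\cap A=0$ by minimality. Hence φ extends to a state annihilating $I$. By Lemma 3.2 with $\Lambda=N_\pi$ and $H=\{e\}$, there is such an extension ψ that vanishes on $A\lambda_g$ for $g\in N_\pi\setminus K$.

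By Lemma 2.3(2), ψ and $\psi\circ E_K$ agree on $R$. So $\psi\circ E_K$ annihilates $J$, and therefore $I$ by Lemma 2.2. Lemma 3.3 and (3) give $I=0$. This proves (2).

Finally, let the action be arbitrary and let $I$ be a maximal ideal. Choose a pure state φ of $A$ annihilating the proper ideal $I\cap A$. It extends to a state annihilating $I$. Apply Lemma 3.2 with $\Lambda=\Gamma_\pi$, $X=\partial_F\Lambda$ and $H=\{e\}$. The group $K$ is amenable, and the resulting state satisfies $\psi=\psi\circ E_K$ by Lemma 2.3(1). Lemma 3.3 and maximality finish the proof. ∎

**Lemma 3.4.** Suppose the action is minimal. If a state ψ of $C$ annihilates an ideal $I$ and agrees with $\varphi\circ E$ on $C_{N_\pi}$, then $I=0$.

*Proof.* By Lemma 2.3(2), $\psi=\varphi\circ E$ on $R$. So φ annihilates the invariant ideal $\overline{E(I\cap R)}$ of $A$, which must then be zero. Since $E$ is faithful, $I\cap R=0$. Apply Proposition 3.1. ∎

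**Proposition 3.5.** Suppose the action is minimal, $H\lhd\Gamma$, and $N_\pi/(N_\pi\cap H)$ is C\*-simple for some π. Then every nonzero ideal of $C$ meets $C_H$ nontrivially.

*Proof.* If $I\cap C_H=0$, the set $S$ of Lemma 3.2 is nonempty. Take $\Lambda=N_\pi$ and $X=\partial_F(N_\pi/(N_\pi\cap H))$. By (F1), $K=N_\pi\cap H$. The resulting state vanishes on $A\lambda_g$ for $g\in N_\pi\setminus H$, and also for $g\in H\setminus\{e\}$. By Lemma 3.4, $I=0$. ∎

**Proof of Theorem 2.** Part (a) is Proposition 3.5 with $H=\{e\}$. The assertion about stabilizers follows from (F2) and normality of $N_\pi$.

For (b), write $\omega=\omega_\pi$. Let $I$ be a proper ideal, so that $I\cap A=0$, and let $K$ be a boundary stabilizer of Λ. Lemma 3.2 gives an extension ψ of φ that annihilates $I$ and $A\lambda_g$ for $g\in\Lambda\setminus K$. Let $(\sigma,\zeta)$ be its GNS pair.

As in Lemma 3.3, $A$ acts on $\overline{\sigma(C_\Lambda)\zeta}$ by a multiple of π. Write this subspace as $\mathcal H_\pi\otimes\mathcal H_1$, with $\sigma(a)=\pi(a)\otimes1$. Since φ is pure, $\zeta=\xi\otimes\eta$, where ξ is the GNS vector of φ. For $s\in\Lambda$, the operator $(V_s^*\otimes1)\sigma(\lambda_s)$ commutes with $\pi(A)\otimes1$. So on this subspace
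$$\sigma(\lambda_s)=V_s\otimes v_s,\qquad v_sv_t=\omega(s,t)v_{st},$$
and η is cyclic for $v$. The formula
$$\psi(a\lambda_s)=\langle\pi(a)V_s\xi,\xi\rangle\langle v_s\eta,\eta\rangle$$
shows that $\langle v_s\eta,\eta\rangle=0$ for $s\notin K$.

Since $K$ is amenable, $v|_K$ and η define a state on $C_r^*(K,\omega)$. Compose it with the canonical expectation from $C_r^*(\Lambda,\omega)$. The GNS representation of the resulting state is $v$. Thus $v$ extends to $C_r^*(\Lambda,\omega)$, and the extension is faithful by simplicity. Extending the canonical trace, we get a state ρ on $B(\mathcal H_1)$ with $\rho(v_s)=0$ for $s\neq e$.

Let $T$ be the isometry $\eta'\mapsto\xi\otimes\eta'$ from $\mathcal H_1$ into the space of σ. The state $x\mapsto\rho(T^*\sigma(x)T)$ annihilates $I$ and agrees with $\varphi\circ E$ on $C_\Lambda$. By Lemma 3.4, $I=0$. ∎

## 4. Proof of Theorem 3(a)

We use Powers averaging in the crossed product, as in [HS, AK]. The additional point is that the estimate survives the insertion of arbitrary contractions of $A$.

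Let $I$ be a proper ideal, so that $I\cap A=0$. Let $x\in I$, $a=E(x)$ and $\varepsilon>0$. Choose a finite set $F\subset\Gamma\setminus\{e\}$ and $b_g\in A\lambda_g$ with $\|x-a-\sum_{g\in F}b_g\|<\varepsilon$. By (F3), choose $s_1,\dots,s_n$ with
$$\sum_{g\in F}\|b_g\|\,\Big\|\frac1n\sum_k\ell(s_kgs_k^{-1})\Big\|<\varepsilon.$$
For contractions $c_k,d_k\in A$, define
$$T(y)=\frac1n\sum_kc_k\lambda_{s_k}y\lambda_{s_k}^*d_k.$$
Lemma 2.1 gives $\|T(x)-T(a)\|<2\varepsilon$. Now $T(x)\in I$, $T(a)\in A$, and $A\to C/I$ is isometric. Hence $\|T(a)\|<2\varepsilon$.

Let π be irreducible and ξ a unit vector. By Kaplansky density, the vectors $\pi(d_k)\xi$ and $\pi(c_k^*)\xi$ can approximate any prescribed unit vectors. Evaluating $\langle\pi(T(a))\xi,\xi\rangle$ therefore gives
$$\frac1n\sum_k\|\pi(\alpha_{s_k}(a))\|\le2\varepsilon.$$
The $s_k$ do not depend on π, so $m(a)=0$. As $m$ is 1-Lipschitz, it vanishes on the invariant ideal $\overline{E(I)}$. This ideal is thus proper, hence zero, and $I=0$.

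It remains to check the three special cases.

* Let $a$ be completely full. Then $\|\pi(a)\|=1$ for all $\pi\in\hat A$, since otherwise π annihilates some $f(a)$ with $f\ge0$ and $f(1)>0$. So $m(a)=1$.
* Let $A$ be prime and $a\neq0$. Any finitely many of the nonempty open sets $\{\pi:\|\pi(\alpha_s(a))\|>\|a\|/2\}$ intersect. So $m(a)\ge\|a\|/2$.
* Let φ be an invariant state and $a\ge0$. Then $\|\frac1n\sum_k\alpha_{s_k}(a)\|\ge\varphi(a)$, so $m(a)\ge\varphi(a)$. ∎

## 5. Reduction to a normal amenable subgroup

Baire category arguments for stabilizers also appear in [BrK, Bo].

**Lemma 5.1.** Suppose Γ satisfies (∗).

1. $N/\operatorname{Rad}N$ is C\*-simple for every $N\le\Gamma$.
2. Let Γ act by homeomorphisms on a Baire space $Y$. Let $(N_y)_{y\in Y}$ be subgroups with $N_{gy}=gN_yg^{-1}$, such that each set $\{y:g\in N_y\}$ is Borel. Then there are pairwise disjoint regular open sets $W_K$, indexed by the amenable subgroups $K$, with $gW_K=W_{gKg^{-1}}$ and the following property. For every $y$ in a dense subset of $Y$, there is $K$ with $y\in W_K$ and $N_y\cap K=\operatorname{Rad}N_y$.

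*Proof.* We define a conjugation-equivariant map κ from subgroups to amenable subgroups, with countable range, such that $N\cap\kappa(N)=\operatorname{Rad}N$.

If Γ has countably many amenable subgroups, put $\kappa(N)=\operatorname{Rad}N$. The quotient $N/\operatorname{Rad}N$ also has countably many amenable subgroups, so (F2) gives (1).

Otherwise $\Gamma\le GL_d(k)$ for a countable algebraically closed field $k$ of characteristic zero. Using Zariski closures, put $\kappa(N)=\Gamma\cap\overline{\operatorname{Rad}N}$. By the Tits alternative, $\operatorname{Rad}N$ is virtually solvable, and hence so is $\kappa(N)$. The group $N\cap\kappa(N)$ is amenable and normal in $N$, so it equals $\operatorname{Rad}N$. Thus $N/\operatorname{Rad}N$ embeds in the linear group $\overline N/\overline{\operatorname{Rad}N}$, and (F2) gives (1). The range of κ is countable because there are only countably many Zariski closed sets.

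For (2), note that $g\in\operatorname{Rad}N_y$ if and only if $g\in N_y$ and $\langle sgs^{-1}:s\in F\rangle$ is amenable for all finite $F\subset N_y$. This is a Borel condition on $y$. In the linear case, $g\in\kappa(N_y)$ if and only if every polynomial over $k$ that is nonzero at $g$ is nonzero somewhere on $\operatorname{Rad}N_y$. This is again Borel.

So the nonempty sets $Y_K=\{y:\kappa(N_y)=K\}$ form a countable Borel partition of $Y$. Let $W_K$ be the unique regular open set that differs from $Y_K$ by a meagre set. Uniqueness gives equivariance. The $W_K$ are disjoint because $Y$ is Baire. The set $\bigcup_K(W_K\cap Y_K)$ is comeagre, hence dense. ∎

**Proposition 5.2.** Suppose Γ satisfies (∗) and the action is minimal. There are an amenable subgroup $K$, with normalizer $L$, and an $L$-invariant ideal $B$ of $A$ such that:

* $A=\bigoplus_{gL\in\Gamma/L}\alpha_g(B)$, and $L$ acts minimally on $B$;
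* $B\rtimes_rL$ is a full corner of $C$;
* for some $\pi\in\hat B$, we have $N_\pi\le L$ and $N_\pi/(N_\pi\cap K)$ is C\*-simple.

*Proof.* The space $\hat A$ is Baire [Di, 3.4.13]. Apply Lemma 5.1 to the inertia groups, and choose $\pi\in W_K$ with $N_\pi\cap K=\operatorname{Rad}N_\pi$. The translates of $W_K$ are disjoint and indexed by $\Gamma/L$. By minimality they cover $\hat A$, and $L$ acts minimally on $W_K$.

Let $B$ be the ideal with spectrum $W_K$, and let $p\in M(A)$ be the central projection onto $B$. Then $pCp=B\rtimes_rL$, and this corner is full. Since $N_\pi$ fixes a point of $W_K$, it lies in $L$. Lemma 5.1(1) gives the last assertion. ∎

**Lemma 5.3.** An amenable subgroup $K\le\Gamma$ with finitely many conjugates lies in $\operatorname{Rad}\Gamma$.

*Proof.* Let $L_0\lhd\Gamma$ be a finite index subgroup normalizing $K$. Then $K\cap L_0\subset\operatorname{Rad}L_0\subset\operatorname{Rad}\Gamma$. So the image of $K$ in $\Gamma/\operatorname{Rad}\Gamma$ is finite and has finitely many conjugates. Its elements have finite conjugacy classes. The elements with finite conjugacy class form an amenable normal subgroup, so this image is trivial. ∎

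**Proof of Theorem 3(b).** In Proposition 5.2, the hypothesis forces $L$ to have finite index. By Lemma 5.3, $K$ is trivial. So $N_\pi$ is C\*-simple, and Theorem 2 applies. ∎

## 6. Proof of Theorem 4

Write $\operatorname{Inj}(D)$ for the injective envelope of a unital C\*-algebra $D$. We use the following results of Hamana ([H1], [H2, Theorem 3.4]; see also [KKS, §2]).

* $\operatorname{Inj}(D)$ is an AW\*-algebra, and automorphisms of $D$ extend uniquely to it.
* $D'\cap\operatorname{Inj}(D)$ is the centre of $\operatorname{Inj}(D)$. It is trivial if $D$ is prime.
* For untwisted actions, $D\rtimes_r\Gamma\subset\operatorname{Inj}(D)\rtimes_r\Gamma\subset\operatorname{Inj}(D\rtimes_r\Gamma)$.

As in [GU, KKS], we build central elements from completely positive maps into the injective envelope. We obtain the required equivariance by minimizing a centre-valued norm.

**Proposition 6.1.** Suppose the action is minimal and $C$ is prime. Let $K\lhd\Gamma$ consist of elements with finite conjugacy class in Γ. Then $C_K$ is Γ-simple.

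*Proof.* By Lemma 2.2, it suffices to show that $I\cap C_K=0$ for each proper ideal $I$ of $C$. By (F4) we may assume the action is untwisted.

Let $\tilde A$ be the minimal unitization. The algebra $\tilde C=\tilde A\rtimes_r\Gamma$ contains $C$ as an essential ideal, so it is prime. Put $Q=\operatorname{Inj}(\tilde A)$. Let $\mathcal P$ be the convex set of unital completely positive maps $\Psi:\tilde C\to Q$ that fix $\tilde A$ pointwise and annihilate $I$. It is nonempty by injectivity, since $I\cap\tilde A=0$.

Each $\Psi\in\mathcal P$ is an $\tilde A$-bimodule map. So $x=\Psi(\lambda_g)$ satisfies
$$xa=\alpha_g(a)x\qquad(a\in\tilde A).\tag{1}$$
Consequently $x^*x$ commutes with $\tilde A$ and is central in $Q$.

Fix a finite conjugation-invariant set $F\subset K\setminus\{e\}$, and put
$$h(\Psi)=\sum_{g\in F}|\Psi(\lambda_g)|^2,\qquad h_0=\inf_{\Psi\in\mathcal P}h(\Psi).$$
The infimum is taken in the boundedly complete lattice of self-adjoint central elements of $Q$. For $\varepsilon>0$, let $\mathcal P_\varepsilon=\{\Psi\in\mathcal P:h(\Psi)\le h_0+\varepsilon\}$.

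*The set $\mathcal P_\varepsilon$ is nonempty.* Every nonzero central projection $p$ dominates a nonzero central projection $p'$ with $p'h(\Psi)\le p'(h_0+\varepsilon)$ for some Ψ. Otherwise $h_0+\varepsilon p$ would be a lower bound for all $h(\Psi)$. Zorn's lemma gives a central partition of unity $(p_i)$ and maps $\Psi_i$ with $p_ih(\Psi_i)\le p_i(h_0+\varepsilon)$. Since $Q$ is an AW\*-algebra, $Q\cong\prod_ip_iQ$. The map $(p_i\Psi_i)_i$ lies in $\mathcal P_\varepsilon$.

*The coefficients converge.* For $\Psi,\Psi'\in\mathcal P_\varepsilon$, the parallelogram identity gives
$$\sum_{g\in F}|\Psi(\lambda_g)-\Psi'(\lambda_g)|^2=2h(\Psi)+2h(\Psi')-4h\big(\tfrac12(\Psi+\Psi')\big)\le4\varepsilon.$$
So for $g\in F$, the nested sets $\{\Psi(\lambda_g):\Psi\in\mathcal P_\varepsilon\}$ shrink in norm to a point $x_g\in Q$ as $\varepsilon\to0$. This point satisfies (1).

*The limits vanish.* The group Γ acts on $\mathcal P$ by $s\Psi=\alpha_s\circ\Psi\circ\operatorname{Ad}\lambda_s^*$. Since $F$ is conjugation-invariant, $h(s\Psi)=\alpha_s(h(\Psi))$. Hence $h_0$ and $\mathcal P_\varepsilon$ are invariant, and $\alpha_s(x_g)=x_{sgs^{-1}}$. Together with (1), this shows that
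$$z=\sum_{g\in F}x_g^*\lambda_g\in Q\rtimes_r\Gamma\subset\operatorname{Inj}(\tilde C)$$
commutes with $\tilde A$ and with every $\lambda_s$. As $\tilde C$ is prime, $z$ is a scalar. Since $e\notin F$, all $x_g$ are zero.

Now let $y\in I\cap C_K$ be positive, and let $\delta>0$. Choose $F$ as above and $a_g\in A$ with $\|y-E(y)-\sum_{g\in F}a_g\lambda_g\|<\delta$. Apply $\Psi\in\mathcal P_\varepsilon$ and let $\varepsilon\to0$. This gives $\|E(y)\|\le\delta$. Hence $E(y)=0$, and $y=0$. ∎

**Lemma 6.2.** Suppose all amenable subgroups of Γ are finitely generated and virtually nilpotent, and let $K\lhd\Gamma$ be amenable. There are normal subgroups $\{e\}=K_0\le\dots\le K_r=K$ of Γ such that each element of $K_{i+1}/K_i$ has finite conjugacy class in $\Gamma/K_i$.

*Proof.* The hypothesis passes to quotients by amenable normal subgroups, and ascending chains of subgroups of $K$ terminate. So it suffices to show that if $K\ne\{e\}$, then some nontrivial element of $K$ has finite conjugacy class in Γ.

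This is clear if $K$ is finite. Otherwise $K$ has a characteristic torsion-free nilpotent subgroup of finite index. Its centre $V\cong\mathbb Z^d$, with $d\ge1$, is normal in Γ. For $g\in\Gamma$, the group $\langle V,g\rangle$ is amenable, hence virtually nilpotent. So a positive power of $g$ acts unipotently on $V$, and the eigenvalues of $g$ are roots of unity.

Let $\Gamma_0$ be the finite index subgroup acting trivially on $V/3V$. If ζ is an eigenvalue of an element of $\Gamma_0$, then $(\zeta-1)/3$ is an algebraic integer whose conjugates all have modulus at most $2/3$. Hence $\zeta=1$. By Kolchin's theorem, $\Gamma_0$ fixes a nonzero vector of $V\otimes\mathbb Q$, and therefore one of $V$. That element has finite conjugacy class. ∎

**Proof of Theorem 4.** (a) Necessity is clear. Suppose the action is minimal and $C$ is prime. The group Γ has countably many amenable subgroups, so Proposition 5.2 applies. Primeness and simplicity are Morita invariant, so we may replace $(A,\Gamma)$ by $(B,L)$. Then $K$ is normal and amenable, and some $N_\pi/(N_\pi\cap K)$ is C\*-simple.

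Take the series from Lemma 6.2. The algebra $C_{K_0}=A$ is Γ-simple. If $C_{K_i}$ is Γ-simple, apply Proposition 6.1 to $C=C_{K_i}\rtimes_r(\Gamma/K_i)$ and the subgroup $K_{i+1}/K_i$. It shows that $C_{K_{i+1}}$ is Γ-simple. By induction, $C_K$ is Γ-simple. By Proposition 3.5, every nonzero ideal of $C$ meets $C_K$ nontrivially. It therefore contains $C_K$ and equals $C$.

(b) In a torsion-free hyperbolic group, every nontrivial amenable subgroup is infinite cyclic and has infinite cyclic normalizer. By (F2), every subgroup that is not infinite cyclic is therefore C\*-simple. Sufficiency follows from Theorem 2.

Conversely, suppose the action is minimal and every $N_\pi$ is infinite cyclic. In Proposition 5.2 we must then have $N_\pi\subset K$, so $L\cong\mathbb Z$. A nontrivial element of $N_\pi\le L$ fixes a nonempty open subset of $\hat B$ pointwise. For a twisted action of $\mathbb Z$ on a separable algebra, this implies that some nonzero ideal of the crossed product meets the coefficient algebra trivially. This is a theorem of Olesen–Pedersen, proved for Fell bundles in [KM]. So $B\rtimes_rL$ is not simple, and neither is $C$. ∎

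## 7. Tracial weights

Let τ be a proper tracial weight on $C$. There is a faithful normal semifinite trace Tr on $\pi_\tau(C)''$ with $\tau=\operatorname{Tr}\circ\pi_\tau$ on $C_+$ [Di, §6.6]. The Pedersen ideal of $A$ is contained in that of $C$, on which τ is finite. So Tr is semifinite on $M$, and there is a unique Tr-preserving normal conditional expectation $\mathbb E$ onto $M$.

We extend $\pi_\tau$ to $M(C)$ and suppress it from the notation. The automorphisms $\alpha_g=\operatorname{Ad}\lambda_g$ of $M$ restrict to a genuine action on $Z$. For tracial states, the coefficients $\mathbb E(\lambda_g)$ were studied by Ursu [Ur].

**Proof of Theorem 5.** Put $x_g=\mathbb E(\lambda_g)$. Then $x_ga=\alpha_g(a)x_g$ for $a\in M$. Hence $h_g=x_g^*x_g\in Z$, and
$$h_g\,(z-\alpha_g(z))=0\qquad(z\in Z).\tag{2}$$
By uniqueness, $\mathbb E$ commutes with $\operatorname{Ad}\lambda_s$. Also $\lambda_s\lambda_g\lambda_s^*=w\lambda_{sgs^{-1}}$ for a unitary $w\in M$. Therefore $\alpha_s(h_g)=h_{sgs^{-1}}$.

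For contractions $a_k\in A$ and elements $g_k\in\Gamma$, Lemma 2.1 gives
$$\Big\|\sum_ka_kx_{g_k}\Big\|=\Big\|\mathbb E\Big(\sum_ka_k\lambda_{g_k}\Big)\Big\|\le\Big\|\sum_k\ell(g_k)\Big\|.$$
By Kaplansky density we may let $a_k\to x_{g_k}^*$ strongly. Taking $g_k=s_kgs_k^{-1}$ yields
$$\Big\|\frac1n\sum_k\alpha_{s_k}(h_g)\Big\|\le\Big\|\frac1n\sum_k\ell(s_kgs_k^{-1})\Big\|.$$
With (F3), this proves the following.

> (†) If $\Lambda\le\Gamma$, μ is a Λ-invariant state of $Z$, and $g\in\Lambda\setminus\operatorname{Rad}\Lambda$, then $\mu(h_g)=0$.

If $\chi(h_g)\neq0$, then $g\in\Gamma_\chi$ by (2). So $g\in\operatorname{Rad}\Gamma_\chi$ by (†). This is the first assertion.

We claim that in cases (a) and (b), $h_g=0$ for all $g\notin\operatorname{Rad}\Gamma$. In case (a), apply (†) with $\Lambda=\Gamma$.

In case (b), apply Lemma 5.1 to the stabilizers $\Gamma_\chi$ on the spectrum of $Z$. This space is extremally disconnected, so the sets $W_K$ are clopen and define projections of $Z$. By hypothesis, every $K$ with $W_K\neq\emptyset$ has finitely many conjugates. By Lemma 5.3, it lies in $\operatorname{Rad}\Gamma$. Thus $\operatorname{Rad}\Gamma_\chi\subset\operatorname{Rad}\Gamma$ for a dense set of χ, and the first assertion proves the claim.

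By the claim, $\mathbb E(a\lambda_g)=0$ for $g\notin\operatorname{Rad}\Gamma$. By continuity, $\mathbb E\circ\pi_\tau=\mathbb E\circ\pi_\tau\circ E_{\operatorname{Rad}\Gamma}$ on $C$. Applying Tr to positive elements gives $\tau=\tau\circ E_{\operatorname{Rad}\Gamma}$. ∎

**Comparison with Suzuki's hypothesis.** Let $\mathcal I$ be the set of positive contractions $a$ in the Pedersen ideal of $A$ such that $\nu(a^n)=\nu(\alpha_g(a^n))$ for all $n$, all $g$, and all proper tracial weights $\nu\le\tau|_A$. By the comparison theorem of [Su], his hypothesis says that $1$ lies in the strict closure of $\mathcal I$.

Take $\nu=\operatorname{Tr}(z\,\cdot)$ with $z\in Z$ and $0\le z\le1$. This shows that $z\mapsto\operatorname{Tr}(za)$ is a bounded invariant positive functional on $Z$ for each $a\in\mathcal I$. If $z\ge0$ is annihilated by all these functionals, then $za=0$ for all $a\in\mathcal I$, and so $z=0$. Thus Suzuki's hypothesis implies condition (a) of Theorem 5.

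**Strictness.** Let $X=\mathbb F_2^{\mathbb N}\setminus\{0\}$, where $\mathbb F_2$ is the field with two elements. Let Γ be a nonabelian free group mapping onto $\bigcup_nGL_n(\mathbb F_2)$, where $GL_n$ acts on the first $n$ coordinates. The action on $X$ is minimal and preserves the Haar probability measure μ.

Since $X$ is not compact, $C_0(X)$ has no completely full element. For any trace extending μ, the set $\mathcal I$ consists of invariant compactly supported functions, so $\mathcal I=\{0\}$. Thus neither of Suzuki's theorems applies, while Theorems 3(a) and 5(a) both do.
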